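\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}
\newcommand\C{\mathbb C}
\newcommand\R{\mathbb R}
\newcommand\Z{\mathbb Z}
\newcommand\g{\mathfrak g}
\newcommand\vac{\mathbf 1}
\newcommand\bw{\mathbf w}
\newcommand\cA{\mathcal A}
\newcommand\cD{\mathcal D}
\newcommand\cE{\mathcal E}
\newcommand\cG{\mathcal G}
\newcommand\cR{\mathcal R}
\newcommand\cX{\mathcal X}
\newcommand\cY{\mathcal Y}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Conf}{Conf}

\begin{document}
\title[Finite decomposition implies rationality]{Finite decomposition implies rationality for conformal embeddings of commutant pairs}
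\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $V$ be a strongly rational vertex operator algebra, and let $U\otimes W\subset V$ be a conformal embedding of two mutual commutants. We prove that $V$ is a finite direct sum of irreducible $U\otimes W$-modules, with finite fusion rules among them, if and only if both $U$ and $W$ are strongly rational. Neither factor is assumed to be finitely generated, rational or $C_2$-cofinite, and no tensor structure on their modules is assumed. If $V$ is not assumed rational, the same hypothesis implies that $U$ and $W$ are $C_2$-cofinite.
\end{abstract}
\maketitle

\section{Introduction}
Let $V$ be a vertex operator algebra with conformal vector $\omega$. A subalgebra with the same conformal vector is said to be conformally embedded. The coset construction produces such subalgebras as tensor products.

\begin{defi}
A \emph{commutant pair} in $V$ is a pair $(U,W)$ of vertex subalgebras, each of which is the commutant of the other, with conformal vectors $\omega^U,\omega^W\in V_2$ such that $\omega^U+\omega^W=\omega$.
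\end{defi}

We study two questions about a conformal embedding for which $V$ is a finite direct sum of irreducible modules.
\begin{enumerate}
\item Does the subalgebra inherit $C_2$-cofiniteness and rationality from $V$?
\item What form does the decomposition take?
\end{enumerate}

Adamovi\'c, Kac, M\"oseneder Frajria, Papi and Per\v se \cite{AKMPP} decided, for almost all maximal equal rank conformal embeddings of affine vertex algebras, whether the decomposition is finite. Question (1) asks what this dichotomy means in general. If $V$ is strongly rational, a positive answer says that the decomposition is finite exactly when the subalgebra is strongly rational. This is widely expected: see the discussion of \cite[Conjecture 1.2]{AvEM}, and \cite[\S 1.1]{M1}, where the conjecture is described as wide open.

The conjecture is known for fixed points of finite groups \cite{Mi1,CM,Ri}. For commutant pairs, the closest result is a theorem of McRae \cite[Main Theorem 5]{M1}: if $V$ and $U$ are strongly rational and $W$ is $C_2$-cofinite, then $W$ is strongly rational. The $C_2$-cofiniteness has been proved for particular families, for instance in \cite{ACL,L}.

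Our main result, Theorem \ref{main}, proves the conjecture for every commutant pair for which the fusion rules among the summands of $V$ are finite. Nothing else is assumed about either factor. The essential step is Theorem \ref{lisse}, which gives the $C_2$-cofiniteness of both factors and does not require $V$ to be rational.

Section \ref{blocks} answers question (2): the decomposition is a bijection between irreducible $U$-modules and irreducible $W$-modules (Theorem \ref{howe}). This was found by Moore and Seiberg \cite{MS} in rational conformal field theory, and proved in \cite{M2} under the assumption that suitable tensor categories exist. We have no such categories, and the usual differential equations \cite{H} are not available either, since they require $C_1$-cofiniteness. We obtain differential equations from the finiteness of the decomposition itself, adapting an idea of Anderson and Moore \cite{AM}. A counting argument of Etingof and Penneys \cite{EP} then gives a form of rigidity.

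In Section \ref{C2} we study the correlation functions of a linear form on $W/C_2(W)$ of large weight, with all points on the real line. Rigidity and the maximum principle force their size to grow rapidly with the number of points. The $C_2$-cofiniteness of $V$ forbids such growth. Rationality is deduced in Section \ref{crit} from a criterion of Wang and Yang \cite{WY}.

We do not prove the conjecture for arbitrary conformal subalgebras. The cases left open are described in Remark \ref{open}.

\section{Setup and preliminary results}

\subsection{Notation}
Vertex operator algebras are complex and of CFT type. Modules are ordinary, with complex weights. We write $M'$ for the contragredient of $M$, and $h(v)$ for the weight of a homogeneous vector. Let $C_p(V)$ be the span of the vectors $a_{(-p)}b$. We call $V$ \emph{strongly finite} if it is simple, self-contragredient and $C_2$-cofinite, and \emph{strongly rational} if it is also rational.

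Throughout, $(U,W)$ is a commutant pair in a strongly finite $V$. Recall that $W=\ker L^U(-1)$ and $U=\ker L^W(-1)$.

\subsection{Pairs of finite type}
Suppose that $V$ is completely reducible over $U\otimes W$. Its irreducible summands are tensor products of irreducible modules \cite[\S 4.7]{FHL}. The submodule generated by $\vac$ is indecomposable, hence irreducible. So $U$ and $W$ are simple. The invariant form of $V$ restricts to them, so they are self-contragredient. Write
\begin{equation}\label{dec}
V=\bigoplus_{i\in I}U^i\otimes W^i,
\end{equation}
where the $U^i$ are pairwise non-isomorphic irreducible $U$-modules and $U^0=U$. Each $W^i$ is a nonzero completely reducible $W$-module, with weights in $\eta_i+\Z_{\ge0}$ for some $\eta_i\in\C$. The description of $U$ and $W$ as kernels gives
\begin{equation}\label{vacuum}
W^0=W,\qquad W\text{ is not a constituent of }W^i\text{ for }i\ne0.
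\end{equation}
Define $i^*\in I$ by $U^{i^*}\cong(U^i)'$.

\begin{defi}
The pair $(U,W)$ is of \emph{finite type} if $V$ is completely reducible over $U\otimes W$, the set $I$ is finite, and the vertex operator of $V$ is a finite sum
\begin{equation}\label{Y}
Y=\sum_{\alpha\in\cA}\cX_\alpha\otimes\cY_\alpha .
\end{equation}
Here each $\alpha$ has a type $(i,j;k)$, and $\cX_\alpha$, $\cY_\alpha$ are intertwining operators of types $\binom{U^k}{U^i\,U^j}$, $\binom{W^k}{W^i\,W^j}$.
\end{defi}

\begin{lemma}\label{ft}
The pair is of finite type in each of the following cases.
\begin{enumerate}
\item $V$ is completely reducible, $I$ is finite, and the fusion rules among the $U^i$ are finite.
\item $V$ is a finite direct sum of irreducible $U\otimes W$-modules, and the fusion rules among them are finite.
\end{enumerate}
\end{lemma}
\begin{proof}
By \cite[Theorem 2.10]{ADL}, an intertwining operator among tensor product modules is a finite sum of tensor products of intertwining operators, provided the fusion rule for one factor is finite. This gives (1).

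In case (2), take three summands for which the component of $Y$ is nonzero. A suitable matrix coefficient in the $U$-factors, multiplied by a power of the variable, is a nonzero intertwining operator for $W$. Tensoring with it embeds the space of intertwining operators for $U$ in that for $U\otimes W$. So the former is finite-dimensional, and the same theorem applies.
\end{proof}

Until the end of Section \ref{C2} the pair is of finite type. We take $\cA$ minimal, so the $\cX_\alpha$ of a given type are linearly independent. For the type $(0,i;i)$ there is one index, and we let $\cX_\alpha,\cY_\alpha$ be the module vertex operators. For $(i,0;i)$ we use their images under skew-symmetry. There are no other indices with an input $0$. Since $U\cong U'$, an index of type $(j,i;0)$ has $j=i^*$, and there is at most one for each $i$.

\subsection{Consequences of $C_2$-cofiniteness}
By \cite{GN}, there is a finite set of homogeneous vectors of positive weight such that $V$ is spanned by the monomials
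\begin{equation}\label{GN}
a^1_{(-m_1)}\cdots a^r_{(-m_r)}\vac,\qquad m_1>\dots>m_r\ge1,
\end{equation}
with all $a^j$ in this set. In particular every $C_p(V)$ has finite codimension.

\begin{lemma}\label{split}
For every $m$ there is $H$ with the following property. Each homogeneous $w\in W^k$ with $\re h(w)>H$ is a linear combination of coefficients of series $\cY_\alpha(w',z)w''$, where $w',w''$ are homogeneous and $\re(h(w')+h(w''))\le\re h(w)-m$.
\end{lemma}
\begin{proof}
Fix a nonzero homogeneous $u\in U^k$ and a large $p$. If $H$ is large, then $u\otimes w$ is a sum of vectors $(u'\otimes w')_{(-p)}(u''\otimes w'')$ with
\[
h(u')+h(w')+h(u'')+h(w'')+p-1=h(u)+h(w).
\]
Apply to the first tensor factor a homogeneous linear form which is $1$ on $u$, and use \eqref{Y}. The inequality holds for large $p$, because the real parts of $h(u')$ and $h(u'')$ are bounded below.
\end{proof}

\section{Conformal blocks and the form of the decomposition}\label{blocks}

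\subsection{Trees}
Let $\Conf_n$ be the space of $n$-tuples $x$ of distinct complex numbers, and let $\cR$ be its ring of regular functions. A \emph{tree} $T$ is an ordering of the leaves $1,\dots,n$ together with a complete bracketing. Its \emph{chamber} is the set of real configurations which decrease in this order. The bracketed subsets are the \emph{nodes}, and the largest node is the root $o$. Each node $S$ has a first part $S'$ and a second part $S''$, which are nodes or leaves.

Let $x_S$ be the coordinate of the last leaf of $S$, and put
\[
z_S=x_{S'}-x_{S''},\qquad \zeta_S=z_S/z_{\widehat S}\quad(S\ne o),
\]
where $\widehat S$ is the parent of $S$. We use $x_o,z_o$ and the $\zeta_S$ as coordinates (cf.\ \cite{Mo}). If $a$ precedes $b$ and $S$ is the smallest node containing both, then $x_a-x_b=z_Sp_{ab}$, where $p_{ab}$ is a polynomial in $\zeta$ with constant term $1$. Let $\cD_T$ be the set of real $\zeta$ with all $\zeta_S\ge0$ and all $p_{ab}>0$.

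A real configuration determines a tree, by splitting it repeatedly at a largest gap. For this tree
\begin{equation}\label{compact}
0<\zeta_S\le n,\qquad p_{ab}\ge1/n,
\end{equation}
so $\zeta$ lies in a fixed compact subset of $\cD_T$.

There are two kinds of \emph{elementary moves} between trees. The first is a change of bracketing $((S_1S_2)S_3)\leftrightarrow(S_1(S_2S_3))$, realized by a path in the chamber. The second is an exchange $(S_1S_2)\to(S_2S_1)$, realized by translating $S_1$ past $S_2$ through the upper or the lower half-plane.

Fix labels $i_1,\dots,i_n\in I$ for the leaves and $i_0$ for the root. A \emph{labelling} $\lambda$ of $T$ assigns labels to the other nodes, and to each node $S$ an index $\lambda(S)\in\cA$ whose type is given by the labels of $S',S'',S$. There are at most $|\cA|^{n-1}$ labellings. For $w_a\in W^{i_a}$ and $w_0\in(W^{i_0})'$, define the \emph{block}
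\[
G_\lambda(w_0,\dots,w_n)=\langle w_0,e^{x_oL(-1)}w_o\rangle,\qquad\text{where } w_S=\cY_{\lambda(S)}(w_{S'},z_S)w_{S''}.
\]
For homogeneous vectors it is $\zeta^\gamma=\prod\zeta_S^{\gamma_S}$ times a formal power series in $\zeta$, and it involves finitely many monomials in $x_o,z_o$. If $S$ has label $k$, then
\begin{equation}\label{gamma}
\gamma_S=\eta_k-\sum_{a\in S}h(w_a).
\end{equation}
Define $F_\lambda$ in the same way from the $\cX_\alpha$.

\subsection{Convergence}
\begin{prop}\label{local}
\
\begin{enumerate}
\item The blocks $G_\lambda$ of a tree $T$ converge for small $\zeta$. They span the stalk of a local system $\cG$ of holomorphic functions on $\Conf_n$, with values in multilinear forms, which does not depend on $T$.
\item After continuation to the chamber, $\zeta^{-\gamma}G_\lambda$ extends holomorphically to a neighbourhood of $\cD_T$. Its Taylor expansion in any subset of the $\zeta_S$ is obtained by cutting $T$ at those nodes and composing the continued blocks of the pieces.
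\item An identity which describes the continuation of a block with two or three leaves along an elementary move remains valid when it is inserted at a node of any tree.
\end{enumerate}
\end{prop}
\begin{proof}
We first show that the $F_\lambda$ are linearly independent. For fixed input labels, the coefficients of $(\cX_\alpha(u,z)u')_\alpha$ span a submodule of the direct sum of the targets. A proper submodule would be killed by a nonzero map to some $U^k$, and this would be a linear relation among the $\cX_\alpha$. So the coefficients span the whole direct sum. Induction on the tree now gives the independence.

Let $K$ be the fraction field of the ring generated by the formal power series in $\zeta$, by $x_o$, and by the complex powers of $z_o$ and the $\zeta_S$. Its field of constants is $\C$. Differentiating a block in $x_a$ amounts to applying $L(-1)$ to its $a$-th argument. Differentiating a shortest linear relation therefore shows that blocks which are independent over $\C$ are independent over $K$.

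Let $\mathbf U=(U^{i_0})'\otimes U^{i_1}\otimes\dots\otimes U^{i_n}$, and define $\mathbf W$ likewise. The correlation functions
\[
\langle u_0\otimes w_0,\,Y(u_1\otimes w_1,x_1)\cdots Y(u_n\otimes w_n,x_n)\vac\rangle
\]
define a pairing $P\colon\mathbf U\times(\cR\otimes\mathbf W)\to\cR$. By associativity, commutativity and \eqref{Y}, its expansion in $K$ is
\begin{equation}\label{P}
P(\xi,\xi')=\sum_\lambda F_\lambda(\xi)\,G_\lambda(\xi').
\end{equation}
Let $\cE$ be the quotient of $\cR\otimes\mathbf W$ by the right kernel of $P$. It does not depend on $T$. Since $L(-1)=L^U(-1)+L^W(-1)$, the operators $\partial/\partial x_a+L^W(-1)_a$ preserve this kernel. They define a flat connection on $\cE$.

Let $r$ be the number of labellings. Choose $\xi_1,\dots,\xi_r\in\mathbf U$ with $\det F_\lambda(\xi_s)\ne0$. By \eqref{P}, the right kernel of $P$ equals both the common kernel of the $G_\lambda$ and that of the $P(\xi_s,\cdot)$. Thus $\cE$ embeds in $\cR^r$. It is finitely generated and has a connection, so it is a vector bundle. The embedding stays injective after tensoring with $K$, so $(G_\lambda)_\lambda\colon K\otimes\cE\to K^r$ is injective. Hence the $G_\lambda$ are formal solutions of $\cE$, and they contain a fundamental system.

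Work at the point $x_o=0$, $z_o=1$, $\zeta=0$. Consider the module over convergent power series generated by all logarithmic derivatives of a finite generating set of $\cE$. The maps $\zeta^{-\gamma}G_\lambda$, with fixed representatives $\gamma$ modulo integers, embed its extension to formal power series in a finitely generated module. By faithful flatness it is finitely generated. So $\cE$ has regular singularities along $\prod\zeta_S=0$. By \cite{D} it is meromorphically equivalent to a system with constant residues, and its formal solutions converge. This proves (1), with $\cG$ the sheaf of solutions of $\cE$.

Consider the face of $\cD_T$ on which a given set of the $\zeta_S$ vanishes. It is connected, and $0$ lies in its closure. Along this face, $\zeta^{-\gamma}G_\lambda$ has a Laurent expansion in the vanishing variables, with analytic coefficients. These coefficients are known near $\zeta=0$, which proves (2).

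For (3), perform the move with the clusters $S_j$ and their union very small. The coefficients of the expansion in these small scales are computed from blocks with two or three leaves, and we continue them one by one.
\end{proof}

By \eqref{compact} and part (2), the restriction of a block to a real line $t\mapsto x+tv$ grows at most like a power near each singular value of $t$ and near $\infty$, on every sector.

\subsection{The vacuum channel}
\begin{lemma}\label{probes}
Let $M$ be a nonzero submodule of $W^i$. There is an index $\alpha_0$ of type $(i^*,i;0)$. Moreover, there are finitely many homogeneous vectors $b_s\in W^{i^*}$, $b'_s\in M$ with the following property. For each $\alpha$ with inputs $(i^*,i)$, the sum of the components of weights $0,-1,-2,\dots$ of $\sum_s\cY_\alpha(b_s,1)b'_s$ is $\vac$ if $\alpha=\alpha_0$, and $0$ otherwise.
\end{lemma}
\begin{proof}
The invariant form pairs $U^i\otimes M$ nontrivially with $U^{i^*}\otimes W^{i^*}$. So $\alpha_0$ exists, and $\cY_{\alpha_0}$ is nonzero on $W^{i^*}\otimes M$. The coefficients of $(\cY_\alpha(b,z)b')_\alpha$, with $b'\in M$, span a submodule of the direct sum of the targets. It projects onto $W$, so by \eqref{vacuum} it contains $(\vac,0,\dots,0)$.

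The span of the elements $(\cY_\alpha(b,1)b')_\alpha$ is stable under $L(0)$, because $[L(0),\cY(b,1)]=\cY((L(0)+L(-1))b,1)$. Its projection to finitely many weight spaces is therefore graded, and the claim follows.
\end{proof}

We call the $b_s,b'_s$ \emph{probes}. They are used as follows. Suppose that two leaves with labels $i^*,i$ form a node. Insert $b_s,b'_s$ there, at distance $t$. Multiply by $t^{h(b_s)+h(b_s')}$, sum over $s$, and take the constant term in $t$. This operation, which we call \emph{contraction}, kills the blocks in which the node has nonzero label. It sends each other block to the block obtained by erasing the node. The same holds if the remaining points depend holomorphically on $t$; they are then evaluated at $t=0$.

Give three leaves the labels $i,i^*,i$, and the root the label $i$. Let $G^{12}$ be the block of the tree $((12)3)$ in which $(12)$ has label $0$. Define $G^{23}$ likewise for $(1(23))$. On the chamber we have
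\begin{equation}\label{zigzag}
G^{12}=\kappa_i\,G^{23}+(\text{blocks in which $(23)$ has nonzero label}).
\end{equation}
Contraction shows that the number $\kappa_i$ is well defined. The next proof is the counting argument of \cite{EP}, written for local systems.

\begin{prop}\label{rigid}
We have $\kappa_i\ne0$.
\end{prop}
\begin{proof}
Let $d_n$ be the rank of $\cG$ for $n$ points with label $i$, $n$ points with label $i^*$, and root label $0$. Then $d_1\ge1$ and $d_n\le|\cA|^{2n}$.

Let $n\ge2$. Let $J$ be a simple arc from a point of the first group to a point of the second, avoiding the other points. Shrink $J$, and move the configuration to the region of small $\zeta$ for a tree in which the ends of $J$ form a node. Let $\cG^J$ be the subspace of the stalk spanned by the blocks in which this node has label $0$, and let $\cG_J$ be the span of the other blocks. Two such deformations differ by elementary moves which keep the node. These moves preserve its label, so both subspaces depend only on $J$. We have $\cG=\cG^J+\cG_J$, and contraction gives $\dim\cG/\cG_J\ge d_{n-1}$.

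Join one point of the second group to the $n$ points of the first by arcs $J_1,\dots,J_n$ which are otherwise disjoint. For $a\ne b$, the path $J_a\cup J_b$ can be deformed to a short real segment. If $\kappa_i=0$, then \eqref{zigzag} and Proposition \ref{local}(3) give $\cG^{J_a}\subset\cG_{J_b}$. The map $\cG\to\bigoplus_b\cG/\cG_{J_b}$ is then surjective, so $d_n\ge nd_{n-1}$. This gives $d_n\ge n!$, which is false for large $n$.
\end{proof}

\begin{theorem}\label{howe}
The modules $W^i$ in \eqref{dec} are irreducible and pairwise non-isomorphic. The pair $(W,U)$ is also of finite type.
\end{theorem}
\begin{proof}
Let $M\subset W^i$ be a nonzero submodule, and let $w_0\in(W^i)'$ vanish on $M$. Then $G^{12}(w_0,w_1,w_2,w_3)=0$ whenever $w_3\in M$. Contract \eqref{zigzag} at $(23)$, using probes with $b'_s\in M$. We get $\kappa_i\langle w_0,e^{x_1L(-1)}w_1\rangle=0$ for all $w_1$. Hence $w_0=0$ and $M=W^i$.

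So \eqref{dec} is a finite sum of irreducible modules, and \eqref{Y} shows that $(W,U)$ is of finite type. By the first paragraph applied to $(W,U)$, the multiplicity space of each irreducible $W$-module is irreducible over $U$. This means that the $W^i$ are pairwise non-isomorphic.
\end{proof}

\subsection{A bound for the monodromy}
From now on the root has label $0$. Let $\cG^*$ denote the dual of the space of sections of $\cG$ over a chamber. For a tree $T$ with that chamber and $\Phi\in\cG^*$, put $|\Phi|_T=\max_\lambda|\Phi(G_\lambda)|$. A \emph{$k$-move} is a path along which one point passes $k$ consecutive points through the upper or the lower half-plane. It induces an isomorphism between the spaces $\cG^*$ of two chambers.

The monodromy need not be unitary, and the obvious bound for a $k$-move is exponential in $k$. We improve it by using the randomized search trees of \cite{SA}.

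\begin{lemma}\label{norm}
There are a constant $A$, independent of $n$, and norms on the spaces $\cG^*$ such that
\[
|\Phi|_T\le\|\Phi\|\le e^{An}|\Phi|_T,\qquad\|\beta\Phi\|\le(k+1)^A\|\Phi\|
\]
for every tree $T$ and every $k$-move $\beta$.
\end{lemma}
\begin{proof}
By Proposition \ref{local}(3), an elementary move changes $|\Phi|_T$ by a bounded factor. Two bracketings of $m$ letters are joined by at most $2m$ elementary moves. Put $|\Phi|=\max_T|\Phi|_T$. It suffices to prove
\begin{equation}\label{amort}
|\beta_r\cdots\beta_1\Phi|\le e^{O(n)}\prod_l(k_l+1)^A\,|\Phi|
\end{equation}
for every sequence of $k_l$-moves $\beta_l$. Indeed, we may then define $\|\Phi\|$ as the supremum of $|\beta_r\cdots\beta_1\Phi|\prod_l(k_l+1)^{-A}$ over all sequences, including the empty one.

Give the $n$ points distinct priorities, uniformly at random. For an ordering of the points, call an interval a \emph{bracket} if each of its neighbours has higher priority than all its elements. A bracket is the union of its highest point and at most two smaller brackets. Resolving threefold unions in a fixed way, we obtain a tree for each ordering.

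Let a point $s$ pass a set $K$ of $k$ points, and let $b$ be the number of sets which are brackets for exactly one of the two orderings. A common bracket either contains $K\cup\{s\}$, or equals $\{s\}$, or is contained in $K$, or is disjoint from $K\cup\{s\}$. The common brackets therefore cut both trees into pieces, and the move takes place in a single piece. A piece with $m$ leaves can be rebracketed, and the move can be performed in it, by $O(m)$ elementary moves. Pieces which are unchanged need none. So $O(b+1)$ elementary moves suffice.

An interval of length $m$ with two neighbours is a bracket with probability $2/((m+1)(m+2))$. For each $m$, only $O(\min(m,k))$ such intervals fail to be intervals with the same neighbours in the other ordering. An interval of length $m$ with one neighbour is a bracket with probability $1/(m+1)$. Only $O(k)$ of these are affected, and at most two of each length occur in each ordering. Hence the expectation of $b$ is $O(\log(k+1))$.

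Summing over $l$, we find a choice of priorities for which the whole sequence takes $O(\sum_l\log(k_l+1))$ elementary moves. This proves \eqref{amort}.
\end{proof}

\section{Finite decomposition and $C_2$-cofiniteness}\label{C2}

This section is occupied by the proof of the following result.

\begin{theorem}\label{lisse}
Let $(U,W)$ be a commutant pair of finite type in a strongly finite vertex operator algebra. Then $U$ and $W$ are $C_2$-cofinite.
\end{theorem}

By Theorem \ref{howe} it suffices to treat $W$. Suppose that $f\in W'$ is nonzero, is homogeneous of weight $D$, and vanishes on $C_2(W)$. We shall reach a contradiction when $D$ is large.

\subsection{Two estimates from function theory}
Let $\mu_\tau$ be the harmonic measure, seen from $\tau$, of a half-plane or of the complement of a segment in $\mathbb P^1$. Let $\Psi$ be a vector-valued holomorphic function on this domain. Suppose that it has continuous boundary values, except at finitely many points where it grows at most like a power. Then (see \cite{Ra})
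\begin{equation}\label{poisson}
\log\|\Psi(\tau)\|\le\int\log\|\Psi\|\,d\mu_\tau .
\end{equation}
For the upper or lower half-plane, real $a,b,t_0$, and $0<s\le1/2$, the Poisson kernel gives
\begin{gather}
\mu_\tau\{t:|a+bt|<s|a+b\tau|\}\le s,\label{h1}\\
\int\log(1+s|t-t_0|)\,d\mu_\tau(t)=O(s\log(1/s))\quad\text{if }|\tau-t_0|\le1.\label{h2}
\end{gather}

Let $\Xi\subset\C/\Z$ be the finite set of classes of the numbers $\eta_k-\eta_i-\eta_j$. Suppose that $\Psi(t)=\sum_m\Psi_m(t-z)^m$, with all exponents in these classes, converges on a punctured disc of radius greater than $r$. The projection to one class is a polynomial of degree less than $|\Xi|$ in the monodromy. So Cauchy's formula gives
\begin{equation}\label{cauchy}
\|\Psi_m\|\le A_0\,r^{-\re m}\max\{\|\Psi(z+re^{i\theta})\|:0\le\theta\le2\pi|\Xi|\},
\end{equation}
where $A_0$ depends only on $\Xi$.

\subsection{An extremal problem}
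We choose constants in the following order.
\begin{itemize}
\item $R>0$ depends only on $A$ and $\Xi$. It is specified in the proof of Proposition \ref{merge}.
\item $B\ge R+2$ is such that $\re\eta_i\ge-B/2$ for all $i$.
\item $H$ satisfies Lemma \ref{split} for $m=B+1$. It also exceeds the real parts of the weights of a fixed set of probes for each $W^i$, and of the $W^i$-components of the generators in \eqref{GN}.
\end{itemize}
The constants in $O(\cdot)$, and the positive constants $c,c'$, may depend on these choices but not on $D$ or $f$. Put
\[
Q=2\lfloor D^{3/5}\rfloor,\qquad E=D+3Q.
\]

Fix homogeneous bases of the $W^i$. A \emph{letter} is a basis vector $w$ with $\re h(w)\le2H+R$. There are finitely many letters, and we may assume that the probes are multiples of letters. The \emph{size} of a letter is $\nu(w)=\re h(w)+B\ge B/2\ge1$. A \emph{word} is a tuple $\bw=(w_1,\dots,w_n)$ of letters with $n\ge2$ and of size $\nu(\bw)=\sum\nu(w_a)\le Q$.

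For a real configuration $x$, let $\Phi_\bw(x)\in\cG^*$ be the linear form which evaluates a section at $x$ on $(f,w_1,\dots,w_n)$. It is homogeneous of degree $D-\sum h(w_a)$. It is translation invariant, because $f$ vanishes on $L(-1)W\subset C_2(W)$. Put
\[
d(x)=\min_{a\ne b}|x_a-x_b|,\qquad\delta(x)=\max_{a,b}|x_a-x_b|,\qquad\ell(x)=\sum_a\nu(w_a)|x_a|,
\]
and, taking suprema over real configurations,
\[
M(\bw)=\sup_{d(x)\ge1}\frac{\|\Phi_\bw(x)\|}{\delta(x)^E},\qquad
N(\bw)=\sup_{d(x)\ge1}\frac{\|\Phi_\bw(x)\|}{\ell(x)^E}.
\]
Let $q=q(\bw)=3Q+\sum\re h(w_a)$. Since $nB\le2Q$, we have $\nu(\bw)+Q\le q\le4Q$. By homogeneity, $M(\bw)$ and $N(\bw)$ are the best constants in
\begin{equation}\label{best}
\|\Phi_\bw(x)\|\le M(\bw)\,\delta(x)^Ed(x)^{-q},\qquad
\|\Phi_\bw(x)\|\le N(\bw)\,\ell(x)^Ed(x)^{-q}.
\end{equation}

These constants are finite. Indeed, \eqref{gamma} gives $\re\gamma_S\ge-\sum_{a\in S}\nu(w_a)$. If $\delta(x)=1$, then $\prod_{S\ni a}\zeta_S\ge d(x)$ for each leaf $a$. So \eqref{compact} and Proposition \ref{local}(2) bound $\|\Phi_\bw(x)\|$ by a multiple of $d(x)^{-\nu(\bw)}$.

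Let $M_\nu$ and $N_\nu$ be the maxima of $M(\bw)$ and $N(\bw)$ over words of size at most $\nu$. We have $\delta\le\ell$, and $\ell\le Q\delta$ if one of the points is $0$. Hence
\begin{equation}\label{compare}
N_\nu\le M_\nu\le Q^EN_\nu .
\end{equation}

Moreover,
\begin{equation}\label{nonzero}
M_{Q/2}>0.
\end{equation}
To see this, extend $f$ to a linear form on $V$, using the vacuum coefficient on $U$ and zero on the summands with $i\ne0$. This form is nonzero on a monomial \eqref{GN} of weight $D$, which has $r\le\sqrt{2D}$. By \eqref{P}, some block is nonzero on $f$ and $r$ letters. Their total size is $O(\sqrt D)$. For large $D$ we have $r\ge2$, since $f$ vanishes on $L(-1)W$ and on all letters.

\begin{lemma}\label{line}
Let $x(t)=x+tv$ with $x,v$ real. Let $\Psi$ be the continuation of $\Phi_\bw(x(t))$ from a nonsingular real value of $t$ to the upper or the lower half-plane. Then
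\[
\log\|\Psi(\tau)\|\le\log M(\bw)-q\log d(x(\tau))+E\int\log\delta(x(t))\,d\mu_\tau(t)+O(Q\log D).
\]
\end{lemma}
\begin{proof}
Along a path in the half-plane between two real values, any two points cross at most once, and all crossings have the same sign. Such a braid is a product of at most $n$ moves. By Lemma \ref{norm}, the boundary values satisfy $\|\Psi(t)\|\le n^{An}\|\Phi_\bw(x(t))\|$.

By \eqref{h1}, the set where $d(x(t))<s\,d(x(\tau))$ has measure at most $n^2s$. So $\int\log d(x(t))\,d\mu_\tau\ge\log d(x(\tau))-O(\log n)$. Now apply \eqref{poisson} and \eqref{best}.
\end{proof}

The next lemma allows us to disregard very degenerate configurations.

\begin{lemma}\label{nondeg}
Let $\epsilon=\exp(-\log^2D)$. If $\delta(x)=1$ and $d(x)\le\epsilon^{n+1}$, then $\|\Phi_\bw(x)\|\,d(x)^q\le M(\bw)/2$.
\end{lemma}
\begin{proof}
For some $\sigma\in\{\epsilon,\dots,\epsilon^n\}$, none of the $n-1$ gaps of $x$ lies in $(\epsilon\sigma,\sigma)$. Let $x(t)$ be obtained by multiplying the gaps of length at most $\epsilon\sigma$ by $t$, and keeping the others. Put $r=1/(2n\epsilon)$. Then $d(x(t))=|t|\,d(x)$ for complex $|t|\le r$, and $\delta(x(t))\le1+\sigma|t|/r$ for all $t$. By Lemma \ref{line} and \eqref{h2}, the continuations from $t=1$ satisfy
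\[
\|\Psi(\tau)\|\le e^{O(Q\log D)}M(\bw)\,(r\,d(x))^{-q}\qquad(|\tau|=r).
\]

Choose a tree in which the clusters collapsing at $t=0$ are nodes. By Proposition \ref{local}(2), each of its blocks is $t^m$ times a function holomorphic for $|t|\le r$, where $\re m\ge-\nu(\bw)$ and $\im m=O(n)$. The maximum principle gives
\[
\|\Phi_\bw(x)\|\,d(x)^q\le e^{O(Q\log D)}r^{\nu(\bw)-q}M(\bw).
\]
Since $q-\nu(\bw)\ge Q$ and $\log r\ge\frac12\log^2D$, the lemma follows.
\end{proof}

\subsection{Cutting a configuration}
\begin{prop}\label{cut}
Let $b=2(H+B)$. If $\nu+b\le Q$, then
\[
M_\nu\le\exp(-cD^{7/10})\,M_{\nu+b}.
\]
\end{prop}
\begin{proof}
Let $\bw$ have size at most $\nu$. Let $x$ be a configuration with smallest point $0$ and largest point $1$. By Lemma \ref{nondeg} we may assume $d(x)>\epsilon^{n+1}$. Put $M'=M_{\nu+b}\,d(x)^{-q(\bw)}$. By Lemma \ref{norm}, it suffices to bound the values at $x$ of the blocks of one tree by $\exp(-cD^{7/10})M'$.

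Choose $y\in[1/3,2/3]$ at distance at least $1/(6n)$ from all the $x_a$. Take a tree $(T_1T_2)$ in which $T_1$ carries the points greater than $y$ and $T_2$ the others. Let $G$ be one of its blocks. Then $T_1$ and $T_2$ have labels $j$ and $j^*$ for some $j$.

Add the probes $b_s\in W^{j^*}$ and $b'_s\in W^j$ to $\bw$. Let $x(t)$ be the configuration in which the points of $T_1$ are translated by $t$, the vector $b_s$ is at $y+t$, the vector $b'_s$ is at $y$, and the points of $T_2$ are fixed. Let $\widetilde G$ be the block of the tree $((T_1\,b_s)(b'_s\,T_2))$ which agrees with $G$ on $T_1$ and $T_2$, and in which both parts of the root have label $0$. Let $\varphi_s(t)$ be its value at $x(t)$, for $t>0$. We claim the following.
\begin{enumerate}
\item[(a)] The constant term of $\sum_st^{h(b_s)+h(b'_s)}\varphi_s(t)$ at $t=0$ is $\kappa_jG(x)$.
\item[(b)] Each $\varphi_s$ extends holomorphically to $\Omega=\mathbb P^1\setminus[-1,0]$.
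\end{enumerate}

For (a), pass to the tree $(((T_1\,b_s)\,b'_s)\,T_2)$. Since $(T_1\,b_s)$ has label $0$, the Jacobi identity shows that $\widetilde G$ becomes the single block in which this node still has label $0$. Now apply \eqref{zigzag} and contract.

For (b), note that the set $Z$ of values of $t$ at which two points collide lies in $[-1,0]$. By Proposition \ref{local}(2), for large $t$ the function $\varphi_s$ is a convergent sum of terms $f(Y(w,t+t_0)w')$, with $w,w'\in W$ and $t_0$ fixed. Since $f$ vanishes on $C_2(W)$, no positive power of $t+t_0$ occurs. So $\varphi_s$ is holomorphic at $\infty$, and $\Omega$ is simply connected.

Put $\rho=1/(20Q)$. The nonzero elements of $Z$ have modulus at least $1/(6Q)$. For complex $t$ we have
\[
d(x(t))\ge\frac{d(x)}{6n}\min(1,\dist(t,Z)).
\]
Adding the probes changes $q$ by $O(1)$, and $\log(1/d(x))=O(Q\log^2D)$. Also $\delta(x(t))\le1+|t|$. Lemma \ref{line} and \eqref{h2} therefore give
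\begin{equation}\label{crude}
|\varphi_s(\tau)|\le e^{O(Q\log^2D)}M'\qquad(\rho/2\le|\tau|\le2\rho,\ |\arg\tau|\le2\pi(|\Xi|+1)).
\end{equation}
Here the sheets beyond the first are reached by a bounded number of $1$-moves.

We now improve this bound on an arc, by applying \eqref{poisson} in $\Omega$. As in Lemma \ref{line}, the boundary values on both sides of $[-1,0]$ satisfy
\[
|\varphi_s(t)|\le e^{O(Q\log^2D)}M'\,\delta(x(t))^E\dist(t,Z)^{-4Q}.
\]
On this segment $\delta(x(t))=\max(1+t,\,y,\,1-y,\,-t)$. This is at most $1$ everywhere, and at most $2/3$ on $[-2/3,-1/3]$.

Let $|\tau|=\rho$ and $|\arg\tau|\le\pi/2$. The map $t\mapsto\sqrt{t/(1+t)}$ sends $\Omega$ onto a half-plane. It shows that the density of $\mu_\tau$ with respect to the arcsine law $\mu_\infty$ lies between $c\sqrt\rho$ and $1/(c\sqrt\rho)$. So $[-2/3,-1/3]$ has measure at least $c'\sqrt\rho$. The set where $\dist(t,Z)<u$ has measure $O(|Z|\sqrt{u/\rho})$, and $|Z|\le Q^2$. Hence $-\int\log\dist(t,Z)\,d\mu_\tau=O(\log D)$, and
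\begin{equation}\label{gain}
|\varphi_s(\tau)|\le\exp\bigl(O(Q\log^2D)-cD\sqrt\rho\bigr)M'\qquad(|\tau|=\rho,\ |\arg\tau|\le\pi/2).
\end{equation}

In the variable $\log(\tau/\rho)$, the region in \eqref{crude} is a fixed rectangle and the arc in \eqref{gain} is a fixed segment inside it. By the two-constants theorem, \eqref{gain} holds for $|\tau|=\rho$ and $0\le\arg\tau\le2\pi|\Xi|$, with a smaller $c$. Now $D\sqrt\rho$ has order $D^{7/10}$, and $Q\log^2D=o(D^{7/10})$. The required bound for $G(x)$ follows from \eqref{cauchy}, claim (a) and Proposition \ref{rigid}.
\end{proof}

\subsection{Merging two points}
\begin{prop}\label{merge}
If $R$ is large enough in terms of $A$ and $\Xi$, then $N_\nu\le e^{O(Q)}N_{\nu-1}$ for $Q/2<\nu\le Q$.
\end{prop}
\begin{proof}
In this proof $A_1,A_2,\dots$ are positive constants which depend only on $A$ and $\Xi$. Letters have bounded size, so the words which occur have at least $cQ$ letters.

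\emph{One moving point.} Place all letters of such a word but one on a set $Z\subset\R$ with $d(Z)\ge1$, and the remaining letter at $t$. Call this configuration $x(t)$, and put
\[
\ell(t)=\ell(x(t)),\qquad g(t)=\|\Phi(x(t))\|\,\ell(t)^{-E}\qquad(t\in\R\setminus Z).
\]
Since $\sum_{z\in Z}|z|\ge c'Q^2$, for large $D$ we have $\ell(t)/\ell(t_0)\le1+D^{-11/10}|t-t_0|$. In particular $\ell(t)^E$ varies by a factor of at most $2$ on an interval of length $2$.

Let $\Psi$ be the continuation of $\Phi(x(t))$ from $t_0\in\R\setminus Z$ to either half-plane. Its boundary value at $t$ differs from $\Phi(x(t))$ by one $k$-move, with $k\le|t-t_0|+1$. By Lemma \ref{norm}, \eqref{poisson} and \eqref{h2},
\begin{equation}\label{one}
\log\bigl(\|\Psi(\tau)\|\,\ell(t_0)^{-E}\bigr)\le A_1+\int\log g\,d\mu_\tau\qquad(|\tau-t_0|\le1).
\end{equation}

For $K\ge16$, put $\chi_K(t)=\min(1,K\dist(t,Z))^K$. The integral of $-\log\chi_K$ over $[z-1/K,z+1/K]$ equals $2$ for each $z\in Z$. If $\dist(\tau,Z)\ge1/8$ and $|\im\tau|\le1$, the Poisson kernel on this interval is at most $4|\tau-z|^{-2}$. Therefore
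\begin{equation}\label{chi}
-\int\log\chi_K\,d\mu_\tau\le A_2,
\end{equation}
independently of $K$.

Fix $z\in Z$, take $t_0=z+1/2$, and expand $\Psi(t)=\sum_m\Psi_m(t-z)^m$ for $0<|t-z|<1$. Let $w'$ and $w''$ be the letters at $t$ and $z$, and use a tree in which they form a node. By Proposition \ref{local}(2), the coordinates of $\Psi_m$ are the values at $Z$ of the blocks in which $w',w''$ are replaced by the coefficient of $u^m$ in $\cY_\alpha(w',u)w''$. We estimate $\Psi_m$ by \eqref{one} and \eqref{cauchy} with $r=1/2$. Each additional turn around $z$ costs a factor of at most $4^A$.

Now let $\bw$ be a word with size in $(\nu-1,\nu]$.

\emph{Case 1: some letter $w$ has $\re h(w)>H$.} Express $w$ by Lemma \ref{split}. Each term gives a word $\bw^+$ in which $w$ is replaced by two letters $w',w''$ with $\nu(w')+\nu(w'')\le\nu(w)-1$. Let $Z$ be a configuration for $\bw$ with $d(Z)\ge1$, in which $w$ is at $z$. Put $w''$ at $z$ and let $w'$ move. By \eqref{best},
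\[
g(t)\le N_{\nu-1}\min(1,\dist(t,Z))^{-4Q}\le16^{4Q}N_{\nu-1}\,\chi_{16}(t)^{-Q/4}.
\]
By \eqref{one}, \eqref{chi} and \eqref{cauchy}, the required coefficient $\Psi_m$ has norm at most $e^{O(Q)}N_{\nu-1}\ell(z)^E$. The number $\ell(z)$ is at most the value of $\ell$ for $\bw$ at $Z$. Lemma \ref{norm} gives $N(\bw)\le e^{O(Q)}N_{\nu-1}$.

\emph{Case 2: all letters have $\re h\le H$.} We may assume $N(\bw)>0$. Choose $x$ with $d(x)=1$ and $\|\Phi_\bw(x)\|\ell(x)^{-E}\ge N(\bw)/2$. Let one of two points at distance $1$ move, and call its initial position $t_1$. Then
\begin{equation}\label{extremal}
\begin{gathered}
\dist(t_1,Z)=1,\qquad g(t_1)\ge N(\bw)/2,\\
g(t)\le N(\bw)\quad\text{whenever }\dist(t,Z)\ge1.
\end{gathered}
\end{equation}

Take $K=2H+B+16$, so that $\re m\ge-K$ for every exponent $m$. Then $S=\sup_{\R\setminus Z}g\chi_K$ is finite, and $S\ge N(\bw)/2$. At every $z\in Z$, the estimates \eqref{one}, \eqref{chi} and \eqref{cauchy} give
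\[
\|\Psi_m\|\le A_3\,2^{\re m}S\,\ell(z)^E .
\]
If $\re m<R$, the vector which replaces $w',w''$ is a combination of letters of size at most $\nu(w')+\nu(w'')-1$, because $B\ge R+1$. For these $m$ we therefore also have
\[
\|\Psi_m\|\le e^{O(Q)}N_{\nu-1}\,\ell(z)^E .
\]
Summing the series, we obtain
\[
g(t)\chi_K(t)\le A_4\,2^{-R}S+e^{O(Q)}N_{\nu-1}\qquad(\dist(t,Z)\le1/4).
\]
If the second term is at least $2^{-R}S$, we are done. Otherwise $g\chi_K\le\theta S$ on this set, where $\theta=(A_4+1)2^{-R}$. We show that this is impossible for large $R$.

Let $1/4\le\dist(t_0,Z)\le1$. For $\tau$ on the circle $|\tau-t_0|=1/8$, the set $\{t:\dist(t,Z)\le1/4\}$ has harmonic measure at least $|\im\tau|/A_5$. Insert the bounds for $g\chi_K$ in \eqref{one}, use \eqref{chi}, and average over the circle. Since $\log\|\Psi\|$ is subharmonic in the disc, we get $g(t_0)\le A_6\,\theta^{1/A_7}S$.

Choose $R$ so that $\theta$ and $A_6\,\theta^{1/A_7}$ are both at most $1/4$. This choice depends only on $A$ and $\Xi$. Then $g\chi_K\le S/4$ wherever $\dist(t,Z)\le1$. So $S$ is the supremum over the remaining points, and $S\le N(\bw)$ by \eqref{extremal}. Hence $g(t_1)\le N(\bw)/4$, which contradicts \eqref{extremal}.
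\end{proof}

\subsection{Proof of Theorem \ref{lisse}}
Apply Proposition \ref{cut} $\lfloor Q/(2b)\rfloor$ times. This gives
\[
M_{Q/2}\le\exp(-c'D^{13/10})\,M_Q .
\]
Apply Proposition \ref{merge} $Q/2$ times, and use \eqref{compare}. This gives
\[
M_Q\le Q^Ee^{O(Q^2)}N_{Q/2}\le\exp(O(D^{6/5}))\,M_{Q/2}.
\]
The number $M_{Q/2}$ is finite, and it is positive by \eqref{nonzero}. So the two inequalities are incompatible for large $D$. Thus $W/C_2(W)$ vanishes in large weights, and it is finite-dimensional. \qed

\section{A criterion for finite decomposition}\label{crit}

For a module $X$ over a $C_2$-cofinite vertex operator algebra, let $Z_X(v,\tau)$ be its one-point trace function. These functions lie in the finite-dimensional space of genus one conformal blocks, on which $SL_2(\Z)$ acts. Those of non-isomorphic irreducible modules are linearly independent, and in the rational case they span the space \cite{Z,Mi2}. Let $\mathsf S$ denote the action of $\tau\mapsto-1/\tau$. We use the following criterion.

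\begin{theorem}\cite[Main Theorem 6.22]{WY}\label{WY}
Let $U$ be a simple $C_2$-cofinite vertex operator algebra. If $\mathsf SZ_U$ is a linear combination of the trace functions of irreducible $U$-modules, then $U$ is rational.
\end{theorem}

\begin{theorem}\label{main}
Let $(U,W)$ be a commutant pair in a strongly rational vertex operator algebra $V$. The following conditions are equivalent.
\begin{enumerate}
\item $V$ is a finite direct sum of irreducible $U\otimes W$-modules, and the fusion rules among them are finite.
\item $V$ is completely reducible over $U\otimes W$, only finitely many irreducible $U$-modules occur in it up to isomorphism, and the fusion rules among these are finite.
\item $U$ and $W$ are strongly rational.
\end{enumerate}
\end{theorem}
\begin{proof}
If (3) holds, then $U\otimes W$ is strongly rational. The ordinary modules of such an algebra are finite direct sums of irreducibles, and its fusion rules are finite \cite{ABD}. This gives (1) and (2).

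Assume (1) or (2). By Lemma \ref{ft} and Theorem \ref{lisse}, both $U$ and $W$ are strongly finite. To apply Theorem \ref{WY} we restrict trace functions from $V$, as is done in \cite{M1}.

Every irreducible $V$-module has finite length over $U\otimes W$. On $U\otimes W$, its trace function is therefore a sum of products $Z_XZ_{X_1}$, where $X$ is an irreducible $U$-module and $X_1$ an irreducible $W$-module. Since $V$ is rational, applying $\mathsf S$ to the trace function of \eqref{dec} gives
\begin{equation}\label{S}
\sum_i(\mathsf SZ_{U^i})(u,\tau)\,(\mathsf SZ_{W^i})(w,\tau)=\sum_{X,X_1}s_{X,X_1}\,Z_X(u,\tau)\,Z_{X_1}(w,\tau),
\end{equation}
with constants $s_{X,X_1}$.

Genus one conformal blocks are solutions of a first order linear system in $\tau$ \cite{Z}. As in Proposition \ref{local}, blocks which are independent over $\C$ are independent over the meromorphic functions of $\tau$. So \eqref{S} holds in the tensor product of the two spaces of blocks.

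By Theorem \ref{howe}, the $\mathsf SZ_{W^i}$ are linearly independent. Apply to the second factor a linear form which is $1$ on $\mathsf SZ_W$ and $0$ on the others. We find that $\mathsf SZ_U$ is a linear combination of the $Z_X$. Hence $U$ is rational, and by symmetry so is $W$.
\end{proof}

The first consequence concerns Zhu's conjecture that rationality implies $C_2$-cofiniteness.

\begin{cor}
Let $(U,W)$ be a commutant pair in a strongly finite vertex operator algebra. If $U$ and $W$ are rational and $U$ has finite fusion rules, then both are $C_2$-cofinite.
\end{cor}
\begin{proof}
The algebra $U\otimes W$ is rational, and $U$ has finitely many irreducible modules. Apply Lemma \ref{ft}(1) and Theorem \ref{lisse}.
\end{proof}

In the unitary case the condition on complete reducibility can be dropped.

\begin{cor}
Let $V$ be unitary and strongly rational, and let $(U,W)$ be a commutant pair of unitary subalgebras. Then $U$ and $W$ are strongly rational if and only if $V$ contains finitely many irreducible $U$-modules up to isomorphism, with finite fusion rules among them.
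\end{cor}
\begin{proof}
The orthogonal complement of a $U\otimes W$-submodule is a submodule, so $V$ is completely reducible. Apply Theorem \ref{main}.
\end{proof}

For example, let $V=V_k(\g)$ be a simple affine vertex algebra at positive integer level, and let $W$ be the commutant of the currents of a semisimple subalgebra $\g^0$. The commutant $U$ of $W$ is a conformal extension of $V_{\mathbf k}(\g^0)$, hence $C_2$-cofinite \cite{ABD}. So the corollary applies, whether or not $\g^0\subset\g$ is conformal.

\begin{rem}\label{open}
The following cases of question (1) are not treated here.
\begin{enumerate}
\item Conformal subalgebras which do not come from a commutant pair. The differential equations of Proposition \ref{local} depend on the tensor factorization.
\item Commutant pairs with finite decomposition but infinite fusion rules. The conjecture predicts that there are none. We use the fusion rules only to obtain \eqref{Y}.
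\item Algebras $V$ which are not $C_2$-cofinite, such as the affine vertex algebras at the non-integrable levels of \cite{AKMPP}. For these, \cite[Conjecture 1.2]{AvEM} predicts that the map of associated varieties is dominant.
\end{enumerate}
\end{rem}

\end{document}
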